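\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathbf W}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\N}{\mathcal N}
\newcommand{\CC}{\mathcal C}
\newcommand{\ff}{\mathbf f}
\newcommand{\cc}{\mathbf c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lea}{\lessapprox}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\ul}{\mathrm{ul}}

\begin{document}

\title{Two dimensional water waves with bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

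\begin{abstract}
We study gravity waves on deep water in two dimensions, for initial data of size $\epsilon$ in $C^n$ which are otherwise arbitrary. No decay, periodicity or randomness is assumed, and the energy may be infinite. We prove two results: (i) the solution exists, stays small and follows the linear flow up to time $\epsilon^{-2+\kappa}$, where $\kappa\to0$ as $n\to\infty$, and (ii) the exponent $2$ is optimal, in the sense that some such data develop slopes of order one and arbitrarily large curvature by time $\epsilon^{-2-\kappa}$. The proof combines an explicit normal form for the moments of the fluid domain, a non-concentration bound for wave packets, and weighted energy estimates in holomorphic coordinates.
\end{abstract}

\maketitle

\section{Introduction}

We study irrotational gravity waves on a two dimensional fluid of infinite depth, with no surface tension. There are no three wave resonances in this problem. One therefore expects waves of steepness $\epsilon$ to obey linear theory for about $\epsilon^{-2}$ periods. This prediction refers only to the local size of the waves, and not to the extent of the sea which they cover. Our aim is to prove it in that generality.

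The local theory for large data in Sobolev spaces is due to Wu \cite{wu97}. Small localized data give almost global solutions \cite{wu09,HIT}, and in fact global ones \cite{AD,IP,IT2}. Without localization, Hunter, Ifrim and Tataru \cite{HIT} proved the cubic lifespan $\epsilon^{-2}$ for data of size $\epsilon$ in Sobolev spaces on $\R$ or $\mathbb S^1$; see \cite{AIT} for lower regularity. This was extended to $\epsilon^{-3}$ in \cite{BFP,wu20}, and on the line to $\epsilon^{-4}$ in \cite{Zheng} and $\epsilon^{-6}$ in \cite{DIP1}. Decaying perturbations of periodic waves are treated in \cite{Su}. All these long time results need a small $L^2$ based norm, taken over the line or over one period. A sea of steepness $\epsilon$ violates this condition as soon as it contains more than $\epsilon^{-2}$ waves.

Less is known when only the local size is controlled. There is a local in time theory in uniformly local spaces \cite{ABZ}, and for quasiperiodic data \cite{IWZ}. Deng, Ionescu and Pusateri \cite{DIP2} obtained the first long time result with large energy: on large tori, Gaussian random data of amplitude $\epsilon$ yield solutions up to time $\epsilon^{-8/3+}$ with high probability. They stress that randomness is essential for this, and that the earlier deterministic results all assume small total energy.

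Here we determine the time scale on which randomness becomes necessary. We prove:

(i) an almost cubic lifespan bound for \emph{all} data which are small in $C^n$;

(ii) the failure of any uniform regularity bound beyond the cubic time scale.

Let the fluid occupy $\{y<\eta(t,x)\}$, and let $\psi$ be the trace of the velocity potential on the surface. We set gravity equal to one. The equations, in the form of Zakharov and Craig--Sulem \cite{Zak,CS}, are
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\eta_t=G(\eta)\psi,\\
&\psi_t=-\eta-\frac12\psi_x^2+\frac{(\eta_t+\eta_x\psi_x)^2}{2(1+\eta_x^2)}.
\end{aligned}\right.
\end{equation}
The Dirichlet to Neumann operator $G(\eta)$ is defined through the harmonic extension whose gradient is bounded and tends to zero with the depth. We measure the data by
\[
\|(\eta,\psi)\|_{\CC^n}=\|\eta\|_{C^n(\R)}+\|\psi_x\|_{C^{n-1}(\R)}+\sup_{x\ne x'}\frac{|\psi(x)-\psi(x')|}{|x-x'|^{1/2}} .
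\]
This is controlled by $\|\eta\|_{C^n}+\|\psi\|_{C^n}$, but it also allows unbounded potentials. We denote by $(\eta_\lin,\psi_\lin)$ the solution of $\eta_t=|D|\psi$, $\psi_t=-\eta$ with the same data, and we write $\la t\ra=\max\{1,|t|\}$. Our main result is as follows.

\begin{theorem}\label{t:main}
Let $0<\kappa<1$ and $l\ge3$. There exist $n$ and $\epsilon_0>0$ such that, if
\[
\|(\eta_0,\psi_0)\|_{\CC^n}\le\epsilon\le\epsilon_0,
\]
then \eqref{ww} has a classical solution with these data for $|t|\le\epsilon^{-2+\kappa}$. It satisfies
\begin{equation}\label{main1}
\|(\eta,\psi_x)(t)\|_{C^l}\le\epsilon^{1-\frac\kappa{10}}\la t\ra^{\frac12},
\end{equation}
and, on every interval $J$ of length $\la t\ra$,
\begin{equation}\label{main2}
\Big(\frac1{|J|}\int_J|\partial_x(\eta-\eta_\lin,\psi-\psi_\lin)(t,x)|^2\,dx\Big)^{\frac12}\le\epsilon^{2-\frac\kappa{10}}\la t\ra^{\frac12}.
\end{equation}
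If the data are in $H^\infty(\R)$, or are smooth and periodic with any period, then this is the unique smooth solution in the same class.
\end{theorem}

The right side of \eqref{main2} is $o(\epsilon)$ on the whole time interval. The growth in \eqref{main1} is caused by dispersive focusing: waves which start in an interval of length $t$ can all meet at one point at time $t$. The same effect limits the time scale.

\begin{theorem}\label{t:sharp}
Let $0<\kappa<1$ and $n\ge2$. There is $c>0$ such that for all small $\epsilon$ there are $H^\infty(\R)$ data with $\|(\eta_0,\psi_0)\|_{\CC^n}\le\epsilon$ whose solution satisfies
\[
\|\eta_x(t)\|_{L^\infty}\ge c,\qquad\|\eta_{xx}(t)\|_{L^\infty}\ge\epsilon^{-c}
\]
at some time $0<t\le\epsilon^{-2-\kappa}$.
\end{theorem}

Theorem~\ref{t:sharp} follows quickly from the known decay of localized solutions, and the substance of the paper is Theorem~\ref{t:main}. We do not reach the endpoint $\kappa=0$, and we do not address uniqueness for general bounded data. Also, Theorem~\ref{t:sharp} rules out uniform bounds, but it does not produce a singularity.

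The main difficulty is that at each time $t$ there may be a focus somewhere on the line. Thus no pointwise bound better than $\epsilon t^{1/2}$ is available. With this bound, the cubic energy estimates of \cite{HIT} lose control at $t\approx\epsilon^{-1}$, and the quintic estimates of \cite{DIP1} at $t\approx\epsilon^{-6/5}$. One has to use the fact that a given wave passes through few foci, and to show that the nonlinear flow preserves this property. We do so in three steps.

First, we find a variable $u$, with negative frequencies and with $\Im u\approx\eta$, which solves
\begin{equation}\label{model}
u_{tt}+iu_x=\partial_xP\big[\bar u_xu_t^2-2u_t\,\partial_x\bar P(\bar uu_t)+\text{quartic}\big].
\end{equation}
Here $P$ and $\bar P$ are the projections onto negative and positive frequencies. All cubic terms have the type $u\bar uu$, so only the trivial four wave resonances occur. The cancellation of the other resonances was found by Dyachenko and Zakharov \cite{DZ}; see also \cite{CW,BFP,DIP2,Simson}. We obtain the explicit form \eqref{model} by a short computation with the exponential moments of the fluid domain. These are related to the moments of Richardson \cite{Rich} and to the nonlocal formulation in \cite{AFM}.

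Second, we decompose $u$ into wave packets adapted to a time $T$. We label each packet by its velocity and by its initial position divided by $T$. For bounded data, the packets in a square of side $r$ carry energy $O(\epsilon^2Tr)$. We prove that \eqref{model} propagates this non-concentration bound as long as $\epsilon^2T$ is polynomially small. The argument uses Bourgain's spaces \cite{Bourgain} and the bilinear approach to $L^4$ estimates \cite{Cordoba,TVV}. It is related to the almost critical estimates for the cubic Schr\"odinger equation in \cite{Grunrock,Guo}, and to the use of bilinear $L^2$ bounds for non-localized data in \cite{IT-cubic}. For that equation with slowly decaying or bounded data, see also \cite{Schippa,Klaus}.

These two steps lose derivatives, so, as in \cite{DIP2}, we apply them only below a frequency which is a small power of $1/\epsilon$. In the third step we control the remaining frequencies by modified energies in holomorphic coordinates, in the spirit of \cite{HIT}. High frequency waves are slow, and the rest of the solution sweeps past them. We exploit this with a ghost weight in the sense of Alinhac \cite{Alinhac}. The weight is built from a momentum density, as in the Morawetz estimates of \cite{AlIT}.

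The normal form is derived in Section~\ref{s:nf}. Section~\ref{s:wp} contains the wave packet estimates, which are applied in Section~\ref{s:point}. The high frequency energy estimates are in Section~\ref{s:ee}, and the two theorems are proved in Section~\ref{s:proof}. Appendix~\ref{s:app} compares the Eulerian and holomorphic variables.

\section{The normal form}\label{s:nf}

\subsection{Notation}
Until Section~\ref{s:proof} we consider a smooth solution on $[0,T']$, either periodic or in $H^\infty(\R)$, with data of size $O(\epsilon)$ in $\CC^n$. Periodic functions are viewed as functions on $\R$, and $P$, $\bar P$ annihilate constants. We assume that $T'\le T$ and $1\le T\le\epsilon^{-2+\kappa}$, and we set
\[
\delta=\epsilon T^{\frac12},\qquad\delta_1=\delta^{\frac9{10}},\qquad\Lambda=\epsilon^{-\gamma},\qquad\gamma=\kappa/C_0,
\]
where $C_0$ is a large absolute constant. Thus $\epsilon\le\delta\le\Lambda^{-C_0/2}$. Large integers $K\ll m_0\ll m\ll n$ are chosen in this order, depending on $\kappa$ and $l$, and $\epsilon_0$ is chosen last.

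Constants in $\lesssim$ may depend on $\kappa$ and $l$. We write $A\lea B$ if $A\lesssim\Lambda^CB$ with an \emph{absolute} constant $C$, independent of $C_0,K,m_0,m,n$. In particular $\log(1/\epsilon)\lea1$. We use the notation $|f|_m=\sum_{j\le m}|\partial_x^jf|$ and the norms
\[
\|f\|_{L^p_\ul}=\sup_{|J|=T}\|f\|_{L^p([0,T']\times J)},\qquad
\|f\|_*=\sup_{|J|=T}\ \sup_{0\le t\le T'}\|f(t)\|_{L^2(J)}.
\]
Let $S_\nu$ be a smooth even Fourier cutoff, equal to $1$ for $|\xi|\le\nu$ and to $0$ for $|\xi|\ge2\nu$. We put $S=S_{10\Lambda}$ and $\LL=\partial_t^2+i\partial_x$. On negative frequencies $i\partial_x=|D|$.

\subsection{The moments of the fluid domain}
Let
\[
z=x+i\eta,\qquad g=\psi_x-i\eta_t,\qquad\eta^\flat=S_{\epsilon^{100}}\eta_0 .
\]
Then $g/z_x$ is the trace of the complex velocity, which is holomorphic in the fluid. The second equation in \eqref{ww} reads $\psi_t=-\eta-\frac12\Re(g^2/z_x)$. The time independent function $\eta^\flat$ is a local mean sea level. We remove it because $P$ is unbounded on $L^\infty$. Define
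\[
w=2iSP\Big[\eta-\eta^\flat+\sum_{j\ge2}\frac{(i\partial_x)^{j-1}\eta^j}{j!}\Big],\qquad
\T f=SP\sum_{j\ge0}\frac{(i\partial_x)^j(\eta^jf)}{j!}.
\]

\begin{lemma}\label{l:exact}
The following identities hold:
\begin{equation}\label{exact}
\T\bar g=0,\qquad w_t=-\T g,\qquad\LL w=\partial_x\T\Big(\frac{g^2}{z_x}\Big)+2\partial_xP\eta^\flat .
\end{equation}
\end{lemma}

\begin{proof}
Up to the symbol of $S$, the Fourier transform of $\T f$ at $\xi=-k<0$ is $\int e^{ik\bar z}f\,dx$. The integral is over a period in the periodic case. Cauchy's theorem in the fluid gives $\int e^{-ikz}(g/z_x)\,dz=0$, which is the first identity. From the definitions,
\begin{equation}\label{wx}
w_t=2i\T\eta_t,\qquad w_x=2i\T\eta_x-2i\partial_xP\eta^\flat.
\end{equation}
Since $2i\eta_t=\bar g-g$, we get $w_t=-\T g=-2\T\psi_x$. Next, with $N=g^2/z_x$,
\[
\eta_t\psi_x-i\bar z_x\psi_t=-\tfrac12\Im(Nz_x)+\tfrac i2\bar z_x\Re N+i\bar z_x\eta=\tfrac i2N+i\bar z_x\eta .
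\]
Integrating by parts, we obtain
\[
\frac d{dt}\int e^{ik\bar z}\psi_x\,dx=k\int e^{ik\bar z}(\eta_t\psi_x-i\bar z_x\psi_t)\,dx=\int e^{ik\bar z}\Big(\frac{ik}2N-\eta_x\Big)dx .
\]
Thus $w_{tt}=\partial_x\T N+2\T\eta_x$, and \eqref{wx} gives the last identity.
\end{proof}

\subsection{The bootstrap assumptions}
Let $\ff=(\eta,\eta^\flat,w,g)$, and let $\ff^y$ be its translate by $y$ in space. In the rest of this section and in Sections~\ref{s:point} and \ref{s:ee} we assume that on $[0,T']$
\begin{gather}
\big\||\ff|_m\big\|_{L^\infty}\le\delta_1,\qquad\sup_y\big\||\ff^y|_m\,|g|_m\big\|_{L^2_\ul}\le\delta_1^2,\label{boot1}\\
\|(\eta_x,g)(t)\|_{C^{n-6}}\le\epsilon^{-3}\Lambda^{n/2}.\label{boot2}
\end{gather}
We call a function \emph{negligible} if it is $\lea\epsilon^{100}$ in $C^m$. For $n$ large, \eqref{boot2} shows that $(1-S_\Lambda)(\eta,g)$ is negligible together with ten more derivatives, which is more than we shall apply. So in the expansions below we may treat $\eta$ and $g$ as if their frequencies were at most $2\Lambda$.

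We write $\M_d^e$ for any function which, up to a negligible one, is a sum of expressions
\[
\int f_1(t,x+y_1)\cdots f_N(t,x+y_N)\,d\mu(y),\qquad N\ge d.
\]
Here each $f_i$ is a component of $\ff$ or of $\bar\ff$, at least $e$ of them are $g$ or $\bar g$, and the measures of degree $N$ have total mass $\lesssim(C\Lambda)^{CN}$. For $j\ge1$ the kernel of $S\partial_x^jP$ is $O((C\Lambda)^{j+1}\la x\ra^{-2})$. Hence the nonlinear terms in $w$ and $\T g$ have this form, and the form is preserved by $\partial_x$, $\partial_xP$ and $\partial_x\bar P$. Pairing each factor $g$ with another factor and using \eqref{boot1}, we get for $2\le d\le4$
\begin{equation}\label{M}
\big\||\M_d^0|_m\big\|_{L^\infty}+\big\||\M_d^1|_m\big\|_{L^2_\ul}\lea\delta_1^d,\qquad\big\||\M_4^2|_m\big\|_{L^1_\ul}\lea\delta_1^4 .
\end{equation}

\subsection{The cubic equation}
Our normal form variable is
\[
u=w-\tfrac12\partial_x(w^2)+\tfrac16\partial_x^2(w^3).
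\]
Its frequencies are negative and of size $O(\Lambda)$.

\begin{proposition}\label{p:nf}
The function $u$ solves
\begin{equation}\label{nf}
\LL u=\partial_xP\big[2\eta^\flat+\N(u)+\M_4^2\big],\qquad\N(u)=\bar u_xu_t^2-2u_t\,\partial_x\bar P(\bar uu_t).
\end{equation}
It is related to the original variables by
\begin{equation}\label{back}
\eta=\eta^\flat+\Im u+\M_2^0,\qquad w=u+\M_2^0,\qquad g=-u_t+\M_2^1,
\end{equation}
and by the pointwise bound
\begin{equation}\label{back-point}
|\eta_x-\Im u_x|+|w_x-u_x|+|g+u_t|\lea\|(\eta,w)\|_{L^\infty}\,\la x\ra^{-2}*|(\eta_x,w_x,g)|+\epsilon^{100}.
\end{equation}
\end{proposition}

\begin{proof}
The definition of $w$ gives
\begin{equation}\label{eta-w}
2i\eta=w-\bar w+2i\eta^\flat+\M_2^0 .
\end{equation}
The first two identities in \eqref{exact} give
\[
S\bar Pg=i\partial_x\bar P(\eta g)+\M_3^1,\qquad SPg=-w_t-i\partial_xP(\eta g)+\M_3^1.
\]
In the periodic case $g$ has mean zero. Adding the two relations, we find that $w_t=-g+\M_2^1$, and then that
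\[
g=-w_t+i\partial_x(1-2\bar P)(\eta w_t)+\M_3^1 .
\]
This proves \eqref{back}.

Next, $\T(g^2/z_x)=P[g^2+2i\eta gg_x+\M_4^2]$, and the last formula for $g$ yields
\[
g^2+2i\eta gg_x=w_t^2-2i\eta_xw_t^2+4iw_t\,\partial_x\bar P(\eta w_t)+\M_4^2 .
\]
We substitute \eqref{eta-w} here. The product $ww_t$ is annihilated by $\bar P$. The terms containing $\eta^\flat$ are negligible, because $\eta^\flat$ and $\bar P(\eta^\flat w_t)$ have frequency $O(\epsilon^{100})$ and both appear differentiated. Therefore
\[
\LL w=\partial_xP\big[2\eta^\flat+w_t^2-w_xw_t^2+\N(w)+\M_4^2\big].
\]
In particular $\LL w=\partial_x(w_t^2)+\M_3^2$. On the other hand,
\[
\LL u=\LL w-\partial_x\big(w_t^2+w\LL w\big)+\partial_x^2\big(ww_t^2+\tfrac12w^2\LL w\big).
\]
The quadratic terms cancel. So do the cubic terms outside $\N$, since
\[
-w_xw_t^2-w\,\partial_x(w_t^2)+\partial_x(ww_t^2)=0 .
\]
As $\N(w)=\N(u)+\M_4^2$, we obtain \eqref{nf}.

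Finally we prove \eqref{back-point}. By \eqref{wx} and \eqref{exact}, up to negligible errors, $\eta_x-\Im w_x$ and $g+w_t$ are series in which $S\partial_x^jP$ or $S\partial_x^j\bar P$, $j\ge1$, acts on $\eta^j\eta_x$ or on $\eta^jg$. Also $u_x-w_x=-\partial_x(ww_x)+\frac12\partial_x^2(w^2w_x)$, and likewise for $u_t-w_t$. The kernel bound stated before \eqref{M} now gives \eqref{back-point}.
\end{proof}

\section{Wave packet estimates}\label{s:wp}

In this section all space-time norms without a subscript $\ul$ are taken over $|t|\le2T$. We fix $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

\subsection{Packets and squares}
We write negative frequencies as $\xi=-k$. For dyadic $h$, let $P_h$ be a smooth partition of unity on $k>0$, supported where $h/2\le\sqrt k\le2h$. We consider the range
\begin{equation}\label{range}
10^4/T\le h\lesssim\Lambda^{1/2},
\end{equation}
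and set
\[
\ell=(T/h^3)^{1/2},\qquad r_h=\ell/T,\qquad\text{so that}\quad h^3r_h=\ell^{-1}\le h^2/100 .
\]
Choose $\varphi$ with $\hat\varphi\in C_0^\infty(-1,1)$ and $\sum_{j\in\Z}|\hat\varphi(\xi-j)|^2=1$. The functions
\[
\varphi_p(x)=\ell^{-1/2}e^{-ik_p(x-x_p)}\varphi\big((x-x_p)/\ell\big),\qquad x_p\in\ell\Z,\quad k_p\in\ell^{-1}\Z,
\]
form a tight frame. We keep those whose spectrum meets the support of $P_h$; on their spectra $h/3\le\sqrt k\le3h$. A \emph{packet sum} of scale $h$ and sign $\pm$ is an expression
\[
v=\sum_pc_p(t/T)\,e^{\pm it|D|^{1/2}}\varphi_p .
\]
We allow the lattice of the $x_p$ to be translated, so that translates of packet sums are packet sums.

The packet $p$ has velocity $V_p=\pm1/(2\sqrt{k_p})$. Since $T|\partial_k^2\sqrt k|\approx\ell^2$,
\[
|e^{\pm it|D|^{1/2}}\varphi_p(x)|\lesssim_N\ell^{-1/2}\la(x-x_p-tV_p)/\ell\ra^{-N},\qquad|t|\le2T .
\]
All our parameters are polynomially bounded in $1/\epsilon$. Hence the tails at distance $\Lambda\ell$ from the axes of the packets contribute $O(\epsilon^N)$ times the norms involved, for every $N$. We discard them without further comment.

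A \emph{square of side $r$} is the set $B$ of those $p$ for which $(x_p/T,V_p)$ lies in a given square of side $r$ in the plane. Let $v_B$ be the corresponding part of $v$. With $s=\frac12+\frac\gamma{200}$, we define
\[
\|v\|^2=\sum_p\|c_p\|_{H^s(\R)}^2,\qquad\|v\|_X=\sup_{r\ge r_h}\ \sup_{B\text{ of side }r}r^{-1/2}\|v_B\| .
\]
These are norms on the coefficients. They are invariant under translations, and do not increase if we drop packets or cut off the Fourier transforms of the $c_p$. As all velocities are $O(1/h)$, it suffices up to a constant to take $r\le1/h$ in the supremum.

We record some elementary bounds. By Bessel's and Bernstein's inequalities,
\begin{equation}\label{bern}
\|v\|_{L^\infty L^2}\lesssim\|v\|,\qquad\|v_B(t)\|_{L^\infty}\lesssim(h^3r)^{1/2}\|v_B(t)\|_{L^2}\quad(r\ge r_h).
\end{equation}
If $\sigma\gtrsim1/T$ and $v^\hi$ is obtained by restricting the functions $c_p(t/T)$ to time frequencies $\ge\sigma$ in absolute value, then
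\begin{equation}\label{mod}
\|v^\hi\|_{L^2}\lesssim\sigma^{-1/2}\|v\| .
\end{equation}
The packets which meet a given interval $J$ of length $T$ lie in a square of side $\lea1/h$. Denoting their sum by $v_J$, we have
\begin{equation}\label{local}
\|v_J\|\lea h^{-1/2}\|v\|_X,\qquad\|v\|_{L^\infty}\lea h^{1/2}\|v\|_X .
\end{equation}
Finally, suppose that the spectra of $v$ and $v'$ lie in two intervals on which the group velocities differ by at least $r$. Then
\begin{equation}\label{bilin}
\|vv'\|_{L^2}\lesssim r^{-1/2}\|v\|\,\|v'\| .
\end{equation}
For constant coefficients this follows from Plancherel's theorem, since the map $(k,k')\mapsto(k+k',\pm\sqrt k\pm\sqrt{k'})$ is injective with Jacobian at least $r$. The general case follows by Fourier inversion in the coefficients, because $s>\frac12$.

\subsection{Multilinear bounds}
The non-concentration expressed by the $X$ norm makes up for any lack of transversality.

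\begin{proposition}\label{p:prod}
For packet sums $v$, $v'$ of any signs and of any scales $h$, $h'$ in \eqref{range},
\begin{equation}\label{prod}
\|vv'\|_{L^2}\lea\|v\|_X\|v'\| .
\end{equation}
\end{proposition}

\begin{proof}
Suppose first that the velocities of $v$ and $v'$ lie in two intervals of length $O(r)$ at distance $\approx r$, where $r\gg r_h,r_{h'}$. Split $v=\sum v_j$ according to the interval $[jrT,(j+1)rT)$ which contains $x_p$. Then $\|v_j\|^2\lesssim r\|v\|_X^2$. Only the packets of $v'$ which start within $O(\Lambda rT)$ of that interval meet $v_j$; call their sum $v'_j$. The regions occupied by the $v_j$ overlap $\lea1$ times. So \eqref{bilin} gives
\[
\|vv'\|_{L^2}^2\lea\sum_jr^{-1}\|v_j\|^2\|v'_j\|^2\lea\|v\|_X^2\|v'\|^2 .
\]
The same argument applies without any separation if $h\approx h'$ and $r\approx r_h$. Indeed, in that case \eqref{bilin} follows from \eqref{bern}, as $h^3r_hT=1/r_h$.

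If the signs differ, or if $h/h'\notin[2^{-4},2^4]$, we apply this with $r=1/\min(h,h')$. Otherwise we make a Whitney decomposition of the pairs $(k_p,k_{p'})$. For each dyadic $r$ with $r_h\lesssim r\lesssim1/h$ we get pairs of intervals $I,I'$ of length $h^3r$. Their distance is $\approx h^3r$, or $O(h^3r)$ for the smallest $r$. For fixed $r$ the sets $I+I'$ have bounded overlap, so the corresponding products are almost orthogonal in $x$. We apply the bound above to each pair, and sum the squares over the pairs. Then we sum over the $\lea1$ values of $r$.
\end{proof}

\begin{proposition}\label{p:quad}
Let $v_1,v_2,v_3$ and $\zeta$ be packet sums of any signs, with scales $h_1,h_2,h_3$ and $h$ in \eqref{range}. Assume that the packets of $\zeta$ lie in a square $B$ of side $r\in[r_h,1/h]$. Then
\[
hh_1h_2h_3\Big|\iint\chi(t/T)\,v_1\bar v_2v_3\bar\zeta\,dx\,dt\Big|\lea r^{1/2}\|\zeta\|\prod_{j=1}^3\|v_j\|_X .
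\]
\end{proposition}

\begin{proof}
We normalize the four norms to be $1$ and denote the integral by $\mathcal I$. We give $\zeta$ the index $0$, and write $\omega_j=\pm\sqrt{k_j}$ according to the sign of each factor. The frequencies satisfy $k_1+k_3=k_0+k_2$, and the time oscillation is
\[
\Phi=\omega_1-\omega_2+\omega_3-\omega_0 .
\]

We begin with a bound for nonresonant interactions. Suppose that the $v_j$ are finite sums and that $|\Phi|\ge\sigma$ on the frequencies which contribute. We claim that
\begin{equation}\label{nonres}
|\mathcal I|\lea\sigma^{-1/2}(h^3r)^{1/2}\,\|v_1\|\,\big(\|v_2\|+\|v_3\|\big).
\end{equation}
If $\sigma\ge\Lambda/T$, split the coefficients of each factor at time frequency $\sigma/8$. When all four are low, the integral is $O(\epsilon^N)$ by the decay of $\hat\chi$. The other terms are bounded by expressions of the form
\[
\|\zeta\|_{L^\infty}\|v_1^\hi\|_{L^2}\|v_3v_2\|_{L^2},\quad
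\|\zeta\|_{L^\infty}\|v_2^\hi\|_{L^2}\|v_3v_1\|_{L^2},\quad
\|\zeta^\hi\|_{L^2L^\infty}\|v_1\|_{L^\infty L^2}\|v_3v_2\|_{L^2},
\]
or by the middle one with $2$ and $3$ exchanged. Now \eqref{bern}, \eqref{mod} and \eqref{prod} give \eqref{nonres}. If $\sigma<\Lambda/T$, then $v_1$ itself obeys \eqref{mod} up to a factor $\Lambda^{1/2}$, and we use the first expression.

Write $i\sim j$ if the two factors have the same sign and $h_i/h_j\in[2^{-4},2^4]$. Otherwise $|\omega_i-\omega_j|\gtrsim\max(h_i,h_j)$. There are two cases.

\medskip
{\bf A. Unpaired interactions.} Assume that neither ($1\sim0$ and $3\sim2$) nor ($3\sim0$ and $1\sim2$) holds. Then $|\Phi|\gtrsim h_{\min}$, the smallest of the four scales. To check this we may assume by symmetry that $h_{\min}=h_0$. We have
\[
\Phi(\Phi+2\omega_0)=2(\omega_1-\omega_2)(\omega_3-\omega_2).
\]
If $|\Phi|\ll h_0$, then one factor on the right is $\ll h_0$, say $\omega_3-\omega_2$. Then also $|\omega_1-\omega_0|\ll h_0$, contrary to our assumption.

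The packets of $v_j$ which meet $\zeta$ lie in a square of side $\lea1/\min(h,h_j)\lea1/(hh_j)$. Keeping only those, we have $\|v_j\|\lea(hh_j)^{-1/2}$. So \eqref{nonres} gives
\[
hh_1h_2h_3|\mathcal I|\lea h_{\min}^{-1/2}\,h^{3/2}(h_1h_2h_3)^{1/2}\,r^{1/2}\lea r^{1/2}.
\]

\medskip
{\bf B. Paired interactions.} Here we prove that $|\mathcal I|\lea r^{1/2}$.

Suppose first that all signs agree and all scales are within a factor $2^{30}$ of each other. We insert smooth dyadic cutoffs to
\[
|k_1-k_0|\approx h^3r_1,\qquad|k_3-k_0|\approx h^3r_3,\qquad r\le r_1,r_3\lesssim1/h,
\]
where the pieces with $r_j=r$ include all smaller differences. By symmetry we may take $r_1\le r_3$. Since $\Phi$ is a mixed second difference of $\pm\sqrt k$,
\begin{equation}\label{phase}
|\Phi|\approx h^3r_1r_3\qquad\text{if }r_1>r .
\end{equation}

In the remaining paired case we may assume that $1\sim0$ and $3\sim2$, and the two pairs have opposite signs or widely separated scales. We insert only the first cutoff, and set $r_3=1/\min(h,h_2)$. Then \eqref{phase} still holds, because
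\[
\Phi=(k_1-k_0)\Big(\frac1{\omega_1+\omega_0}-\frac1{\omega_2+\omega_3}\Big).
\]

In both situations there are $\lea1$ pieces. Each cutoff acts as a superposition, of bounded mass, of translations of the factors by $O(\Lambda\ell)$, up to rapidly decaying tails. Such translations do not affect the estimates used for \eqref{nonres}. Because of the frequency cutoffs and the position of $\zeta$, we need only keep the packets of $v_1$ in a square of side $\lea r_1$, and those of $v_2$, $v_3$ in squares of side $\lea r_3$. Thus
\[
\|v_1\|\lea r_1^{1/2},\qquad\|v_2\|+\|v_3\|\lea r_3^{1/2}.
\]
If $r_1=r$, then by \eqref{prod} the piece is bounded by $\|v_2v_1\|_{L^2}\|v_3\zeta\|_{L^2}\lea r^{1/2}$, with translates understood. If $r_1>r$, then \eqref{nonres} and \eqref{phase} bound it by
\[
(h^3r_1r_3)^{-1/2}(h^3r)^{1/2}r_1^{1/2}r_3^{1/2}=r^{1/2}.\qedhere
\]
\end{proof}

\subsection{The inhomogeneous problem}

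\begin{proposition}\label{p:duh}
Let $h$ be as in \eqref{range}. The solution of
\[
(\partial_t\mp i|D|^{1/2})v=|D|^{1/2}P_hF,\qquad v(0)=P_hf,
\]
agrees on $[0,T]$ with a packet sum whose coefficients depend linearly on $(f,F)$. If $F=G+h_1h_2h_3\,v_1\bar v_2v_3$, with $v_j$ as above and $G$ supported in $0\le t\le T'$, then
\[
\|v\|_X\lea T^{1/2}\|P_hf\|_{L^\infty}+\|P_hG\|_{L^1_\ul\cap L^\infty}+\prod_{j=1}^3\|v_j\|_X .
\]
\end{proposition}

\begin{proof}
We take
\[
c_p(t/T)=\chi(t/T)\Big(\la P_hf,\varphi_p\ra+\int_0^t\chi(t'/T)\big\la|D|^{1/2}P_hF(t'),e^{\pm it'|D|^{1/2}}\varphi_p\big\ra\,dt'\Big).
\]
Let $B$ be a square of side $r\in[r_h,1/h]$. For fixed $x_p$, Parseval's identity gives $\sum_{k_p}|\la P_hf,\varphi_p\ra|^2\lesssim\ell\|P_hf\|_{L^\infty}^2$. There are $O(rT/\ell)$ values of $x_p$ in $B$, which accounts for the data.

For the source we use the standard bound $\|\chi\int_0^\cdot c\|_{H^s}\lesssim\|c\|_{H^{s-1}}$. By duality, we have to estimate
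\[
r^{-1/2}\Big|\iint\chi(t/T)\,|D|^{1/2}P_hF\ \bar\zeta\,dx\,dt\Big|
\]
for packet sums $\zeta$ in $B$ with coefficients of unit norm in $\ell^2H^{1-s}$. Split these coefficients at frequency $\epsilon^{-100}$. The high part is $O(\epsilon^{40})$ in $\ell^2L^2$. Since $\ell\le T^2$ and $B$ contains $O(hT)$ packets, it contributes at most $\epsilon^{20}\|P_hF\|_{L^\infty}$, which is acceptable by \eqref{local}. The low part satisfies $\|\zeta\|\lesssim\Lambda$, by the choice of $s$.

The kernel of $|D|^{1/2}$ at this scale has $L^1$ norm $O(h)$. So the cubic term is controlled by Proposition~\ref{p:quad}. For the term $G$, we note that $|\zeta|\lea(h^3r)^{1/2}\lea r^{1/2}$, and that $\zeta$ meets $\lea1/h$ intervals of length $T$.
\end{proof}

\section{Pointwise and bilinear bounds}\label{s:point}

We now improve the assumption \eqref{boot1}.

\begin{proposition}\label{p:low}
Assume \eqref{boot1} and \eqref{boot2}. Then
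\begin{gather}
\big\||\ff|_m\big\|_{L^\infty}\lea\delta,\qquad\sup_y\big\||\ff^y|_m\,|g|_m\big\|_{L^2_\ul}\lea\delta^2,\label{low1}\\
\|(u_t,u_x)\|_*\lea\delta,\qquad\|\partial_x(\eta-\eta_\lin,\psi-\psi_\lin)\|_*\lea\delta^2.\label{low2}
\end{gather}
\end{proposition}

\begin{proof}
Let $u_\lin=2iSP(\eta_\lin-\eta^\flat)$. Then $\partial_tu_\lin=-2SP\partial_x\psi_\lin$ and $\LL u_\lin=2\partial_xP\eta^\flat$. At $t=0$,
\begin{equation}\label{data}
\|P_hu_\lin\|_{L^\infty}+h^{-1}\|P_h\partial_tu_\lin\|_{L^\infty}\lesssim\epsilon\la h\ra^{-2m},
\end{equation}
and $P_hu_\lin(0)=0$ for $h\ll\epsilon^{50}$. In particular $w(0)$ and $w_t(0)=-2\T\psi_x(0)$ are $\lea\epsilon$ in $C^m$. It follows that both Cauchy data of $\tilde u=u-u_\lin$ have the form $\partial_xPf$ with $\|f\|_{C^m}\lea\epsilon^2$.

\medskip
{\bf A. Waves which do not oscillate.} Let $u_\lo$ be the sum of the $P_hu$ over $h<10^4/T$, and define $\tilde u_\lo$ likewise. At such a scale, and for $|t|\le T$, the operators $\cos(t|D|^{1/2})$ and $\sin(t|D|^{1/2})/(T|D|^{1/2})$ have kernels $O(h^2\la h^2x\ra^{-2})$. Hence
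\[
|P_hu_\lin|\lesssim\epsilon\mathbf 1_{h\gtrsim\epsilon^{50}}+\epsilon Th,\qquad|P_h\partial_tu_\lin|\lesssim\epsilon h .
\]
Next, $\LL\tilde u=\partial_xPF$ with $F=\M_3^2$. Since $h^{-2}\gtrsim T$, we get from \eqref{M}
\[
\int_0^{T'}h^2\la h^2x\ra^{-2}*|F|\,dt\lesssim T^{-1}\|F\|_{L^1_\ul}\le\|F\|_{L^2_\ul}\lea\delta^2 .
\]
Duhamel's formula then gives $|P_h\tilde u|+T|P_h\tilde u_t|\lea Th^2\delta^2$. Summing over $h$,
\begin{equation}\label{ulo}
|u_\lo|_m+T|\partial_tu_\lo|_m\lea\epsilon,\qquad|\tilde u_\lo|_m+T|\partial_t\tilde u_\lo|_m\lea\epsilon^2 .
\end{equation}

Consider $\N(u)-\N(u-u_\lo)$. Each of its terms contains either $\partial_tu_\lo$ or $\bar u_\lo$. In the second case the $x$ derivative acts at frequency $O(T^{-2})$, since $u_t$ has negative frequencies. So one factor is $\lea\epsilon/T$. The product of the other two is $\lea\delta_1^2$ in $L^2_\ul$ by \eqref{M}, hence $\lea T\delta_1^2$ in $L^1_\ul$. Thus \eqref{nf} becomes
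\begin{equation}\label{nf2}
\LL u=\partial_xP\big[2\eta^\flat+\N(u-u_\lo)+G\big],\qquad\big\||G|_m\big\|_{L^1_\ul\cap L^\infty}\lea\delta_1^4+\epsilon\delta_1^2\lea\delta^2 .
\end{equation}
We extend $G$ by zero outside $[0,T']$, and regard it as given.

\medskip
{\bf B. The remaining waves.} For $h$ in \eqref{range} put $u_h^\pm=\frac12P_h(u\mp i|D|^{-1/2}u_t)$. Then
\begin{equation}\label{half}
u-u_\lo=\sum_{h,\pm}u_h^\pm,\qquad\partial_t(u-u_\lo)=\sum_{h,\pm}\pm i|D|^{1/2}u_h^\pm ,
\end{equation}
and, as $P_h\eta^\flat=0$,
\begin{equation}\label{system}
(\partial_t\mp i|D|^{1/2})u_h^\pm=\mp\tfrac12|D|^{1/2}P_h\big[\N(u-u_\lo)+G\big].
\end{equation}
We use \eqref{half} to express $\N$ in terms of the $u_h^\pm$. Each factor $u_t$ brings a weight $h_j$. The $x$ derivative acts at frequency $O(h_2^2)$, where $h_2$ is the scale of the conjugated factor. So $\N(u-u_\lo)$ is a superposition, of mass $\lea1$, of products $h_1h_2h_3\,v_1\bar v_2v_3$ in which $v_j$ is a translate of $u_{h_j}^\pm$. Such a product contributes at scale $h$ only if $h\lesssim\max h_j$.

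Consider the Duhamel map for \eqref{system} on families of packet sums, with the norm $\sup_{h,\pm}\la h\ra^{2m}\|u_h^\pm\|_X$. By Proposition~\ref{p:duh}, \eqref{data} and \eqref{nf2}, it is the sum of three parts:
\begin{itemize}
\item the term coming from $u_\lin$, of size $\lea\delta$;
\item the term coming from $G$ and from the data of $\tilde u$, of size $\lea\delta^2$;
\item a trilinear map of norm $\lea1$.
\end{itemize}
Since $C_0$ is large, the map is a contraction on a ball of radius $\lea\delta$. Its fixed point agrees with $(u_h^\pm)$ on $[0,T']$, because \eqref{system} is a locally Lipschitz differential equation for finitely many bounded, frequency localized functions. Hence
\begin{equation}\label{X}
\|u_h^\pm\|_X\lea\delta\la h\ra^{-2m},\qquad\|\tilde u_h^\pm\|_X\lea\delta^2\la h\ra^{-2m}.
\end{equation}

\medskip
{\bf C. Conclusion.} There are $\lea1$ scales. A time or space derivative gains a factor $h$, which absorbs the loss $h^{-1/2}$ in \eqref{local}. So \eqref{X}, \eqref{local} and \eqref{ulo} give
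\[
\big\||(u,u_t)|_m\big\|_{L^\infty}+\big\||(u_t,u_x)|_m\big\|_*\lea\delta,\qquad\|(\tilde u_t,\tilde u_x)\|_*\lea\delta^2 .
\]
We also have
\[
\sup_y\big\||(u,u_t,\eta^\flat)^y|_m\,|u_t|_m\big\|_{L^2_\ul}\lea\delta^2 .
\]
For two packet sums this is \eqref{prod}, with \eqref{local} applied to the second factor. If the first factor comes from $u_\lo$ or $\eta^\flat$, it is $\lea\epsilon$, while the second is $\lea T^{1/2}\delta$ in $L^2_\ul$. If the second factor is $\partial_tu_\lo$, it is $\lea\epsilon$ in $L^2_\ul$.

Now \eqref{low1} follows from \eqref{back} and \eqref{M}. Taking the $\|\cdot\|_*$ norm in \eqref{back-point} and absorbing the small term, we get $\|(\eta_x,w_x,g)\|_*\lea\delta$. So the left side of \eqref{back-point} is $\lea\delta^2$ in that norm. Finally, $\Im\partial_xu_\lin$ and $-\Re\partial_tu_\lin$ agree with $\partial_x\eta_\lin$ and $\partial_x\psi_\lin$ up to negligible errors, for $n$ large. This proves \eqref{low2}.
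\end{proof}

\section{Higher order energy estimates}\label{s:ee}

Our goal in this section is to improve \eqref{boot2}.

\begin{proposition}\label{p:high}
Assume \eqref{boot1} and \eqref{boot2}. Then $\|(\eta_x,g)(t)\|_{C^{n-6}}\lesssim T\Lambda^{n/2}$ on $[0,T']$.
\end{proposition}

We use the holomorphic coordinates of \cite{HIT}. Let $Z=\alpha+W$ be the conformal parametrization of the surface. From now on $X$ denotes $\Re Z$. We set
\[
\W=W_\alpha,\qquad Y=\frac\W{1+\W},\qquad R=\frac g{z_x}\circ X .
\]
The functions $Y$ and $R$ have negative frequencies. By \cite[Section 1]{HIT}, with $D_t=\partial_t+b\partial_\alpha$ we have $D_tZ=\bar R$ and
\begin{equation}\label{YR}
\left\{
\begin{aligned}
&D_tY+|1-Y|^2R_\alpha=(1-Y)M,\\
&D_tR-i(1+a)Y=-ia .
\end{aligned}\right.
\end{equation}
The real coefficients satisfy
\[
b_\alpha=2\Re\,\partial_\alpha P[R(1-\bar Y)],\quad M=2\Re\big(\partial_\alpha P[R\bar Y]-R_\alpha\bar Y\big),\quad a=\frac1{2\pi}\int\frac{|R(\alpha)-R(\beta)|^2}{(\alpha-\beta)^2}\,d\beta .
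\]
At negative frequencies $b$, $M$ and $a$ coincide with
\begin{equation}\label{neg}
R(1-\bar Y),\qquad R\bar Y_\alpha-\bar R_\alpha Y,\qquad-iR\bar R_\alpha ,
\end{equation}
respectively. By Lemma~\ref{l:coord},
\begin{equation}\label{YRsize}
\|(Y,R)(t)\|_{C^{m-2}}\lesssim\delta_1,\qquad\|(Y,R)(0)\|_{C^{n-2}}\lesssim\epsilon .
\end{equation}

\subsection{The weight}
Let
\[
\vartheta(x)=\la x\ra^{-1}\la\epsilon x\ra^{-1},\qquad\rho=\epsilon^2+\vartheta*\big(|u_t|^2+|u_x|^2\big).
\]
We have $\vartheta*\vartheta\lesssim\log(1/\epsilon)\,\vartheta$. Together with Proposition~\ref{p:low}, this gives
\begin{equation}\label{rho}
\vartheta*\rho\lesssim\log(1/\epsilon)\rho,\quad\rho(t,x+y)\lesssim\la y\ra^2\rho(t,x),\quad\rho+\sup_{|J|=T}\int_J\rho\,dx\lea\delta^2 .
\end{equation}
Functions of $x$ are viewed as functions of $\alpha$ through the bi-Lipschitz map $x=X(t,\alpha)$.

\begin{lemma}\label{l:weight}
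a) For $j\le m_0$ we have the pointwise bounds
\[
|\partial_\alpha^j(Y,R)|\lea\rho^{1/2},\qquad|\partial_\alpha^j(a,M,b_\alpha-2\Re R_\alpha)|+|D_ta|\lea\rho .
\]
b) For each $x_0$ there are functions $q(t,x)$ and $e(t)$ such that, for $|x-x_0|\le2T$,
\[
|q|\lea\delta^2,\qquad|q_x|\lesssim\Lambda^{1/10}\rho,\qquad|q_t-\rho|\le e(t),\qquad\int_0^{T'}e\,dt\lea\delta^2 .
\]
\end{lemma}

\begin{proof}
a) We square \eqref{back-point}, convolve with $\vartheta$, and absorb the small term. This gives $\vartheta*|(\eta_x,w_x,g)|^2\lesssim\rho$. So $\eta_x,g,u_t,u_x$ are $O(\rho^{1/2})$ in $L^2$ of the unit interval centered at $x$. They are also bounded in $C^{m-1}$. Since $\rho\ge\epsilon^2$ and $m\gg m_0$, interpolation yields
\begin{equation}\label{interp}
|\partial_x^j(\eta_x,g,u_t,u_x)|\lesssim\Lambda^{1/100}\rho^{1/2},\qquad j\le m_0+10 .
\end{equation}
This proves the bound for $R$. For $Y$ we use $\W=2i\partial_\alpha P(\eta\circ X)$, together with
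\[
|\partial_\alpha Pf(\alpha)|\lesssim\|f'\|_{C^1([\alpha-1,\alpha+1])}+\vartheta*|f'|(\alpha)+\epsilon\|f\|_{L^\infty}.
\]
The last inequality is obtained by splitting the Hilbert transform at distances $1$ and $1/\epsilon$, and integrating by parts in the outer region. In this way we get the first bound for $j\le m_0+5$.

The quadratic bounds follow from this and \eqref{rho}, because the kernels in the formulas for $a$, $M$ and $b_\alpha$ decay like $\alpha^{-2}$. For $D_ta$, writing $[f]=f(\alpha)-f(\beta)$, we use \eqref{YR} and
\[
D_ta=\frac1{2\pi}\int\Big(2\Re\big([\bar R][D_tR]\big)+\Big(b_\alpha(\beta)-\frac{2[b]}{\alpha-\beta}\Big)|[R]|^2\Big)\frac{d\beta}{(\alpha-\beta)^2}.
\]

b) The density $p=2\Re(\bar u_tu_x)-2\Im(\bar u_xu_{xt})$ satisfies
\[
p_t=\partial_x\big(|u_t|^2+|u_x|^2\big)+f,\qquad f=2\Re(u_x\overline{\LL u})-2\Im(\bar u_x\partial_x\LL u).
\]
By \eqref{nf} we have $f=\M_4^2$, so $\|f\|_{L^1_\ul}\lea\delta^2$. Define
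\[
q(t,x)=\frac1T\int_{x_0}^{x_0+T}\int_{x_1}^x(\vartheta*p)(t,x')\,dx'\,dx_1 .
\]
The bounds for $q_x$ and $q$ follow from \eqref{interp} and \eqref{rho}. The bound for $q_t$ holds with
\[
e(t)=\int_{|x-x_0|\le2T}\big(T^{-1}\rho+\vartheta*|f|\big)\,dx.\qedhere
\]
\end{proof}

\subsection{Reduction to a cubic equation at high frequency}
Fix a dyadic $\lambda\ge\Lambda^{1/2}$. The letter $A$, with or without indices, denotes a multiplier $A(D/\lambda)$ whose symbol is smooth, independent of $\lambda$, and supported in $[-4,-\frac14]$. Let $Y_\lambda$, $R_\lambda$ be the usual Littlewood--Paley pieces, and let $k_\lambda(\alpha)=\lambda\la\lambda\alpha\ra^{-10}$. With a large absolute constant $C_1$, we set
\[
U_\lambda=|Y_\lambda|+\lambda^{1/2}|R_\lambda|,\qquad U^*=\sum_{\lambda'\ge\lambda/C_1}(\lambda'/\lambda)^3\,k_\lambda*U_{\lambda'} .
\]
Thus $|AY|+\lambda^{1/2}|AR|\lesssim U^*$.

Let $\Omega$ be $|D|^{1/2}$ times a smooth real cutoff to $-\xi\approx\lambda$, equal to $1$ on $[-4\lambda,-\lambda/4]$. We define $\cc=(1+a)^{1/2}|1-Y|$ and
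\[
\PP_\pm=D_t+\tfrac12b_\alpha\mp i\cc^{1/2}\Omega\,\cc^{1/2},\qquad U_\pm^A=(1+a)^{1/2}AY\pm|1-Y|\,|D|^{1/2}AR .
\]
The spatial part of $\PP_\pm$ is skew-adjoint.

\begin{lemma}\label{l:reduce}
For each $A$ and each sign there is a function $V$ such that, pointwise,
\[
|V-U_\pm^A|\lea\rho^{1/2}U^*,\qquad|\PP_\pm V|\lea\rho\,U^* .
\]
\end{lemma}

\begin{proof}
Call a term an \emph{error} if it is $\lea\rho U^*$. We take $K\ge10+4/\gamma$, so that $\lambda^{3-K}U^*\le\epsilon^2U^*$ is an error. We say that an expression is \emph{of order $j$}, for an integer $j\ge0$, if up to an error it is a finite sum of terms
\[
\lambda^{-j'/2}f\cdot AY,\qquad\lambda^{-j'/2}f\cdot\lambda^{1/2}AR,\qquad j'\ge j,
\]
where $f$ is $\partial_\alpha^iY$ or $\partial_\alpha^iR$ with $i\ge1$, or the conjugate of one of these. The number of derivatives which occur below is bounded in terms of $K$, and we take $m_0$ larger than this number. By Lemma~\ref{l:weight}, an expression of order $0$ becomes an error when multiplied by a function $\lea\rho^{1/2}$. In particular, the terms above may equally well be written as sums of terms $\lambda^{-j'/2}fU_\pm^{A'}$.

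\medskip
{\bf A. Expansions.} For the products in \eqref{YR} and \eqref{neg} we use
\begin{equation}\label{expand}
A(f_1f_2)=\sum_{j<K}\lambda^{-j}\big(\partial_\alpha^jf_1\,A_jf_2+\partial_\alpha^jf_2\,A_jf_1\big)+O(\lambda^{2-K}U^*),\qquad A_0=A .
\end{equation}
To prove this, let $f_i^\hi=(1-S_{\lambda/100})f_i$. Then
\[
A(f_1f_2)=A(f_1f_2^\hi)+A(f_2f_1^\hi)-A(f_1^\hi f_2^\hi).
\]
In the first two terms we apply Taylor's formula, under the kernel of $A$, to the factor which is not truncated. In the last term we use $|f_1^\hi|\lesssim\lambda^{-K}$. The remainder is $O(\lambda^{-K}k_\lambda*(|f_1^\hi|+|f_2^\hi|))$. Each dyadic piece of $f_i^\hi$ contains a factor $Y$ or $R$, or a conjugate, of comparable or higher frequency and with at most one derivative. This gives \eqref{expand}. No bound on $b$ itself is needed, only on its derivatives.

Similarly, if $\partial_\alpha^Kf$ is bounded and $|v|\lesssim U^*$, then Taylor's formula gives
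\begin{equation}\label{expand2}
[\Omega,f]v=\sum_{1\le j<K}\lambda^{\frac12-j}\,\partial_\alpha^jf\ \Omega_jv+O(\lambda^{1-K}U^*),
\end{equation}
where the $\Omega_j$ are smooth multipliers of order zero at frequency $\lambda$.

\medskip
{\bf B. Diagonalization.} Apply \eqref{expand} to \eqref{neg}, and recall that $A_j\bar Y=A_j\bar R=0$. We find that $AM$ and $\lambda^{1/2}Aa$ are of order $0$, and that
\[
\lambda^{1/2}|Ab-AR|+\big|A(|1-Y|^2)+AY\big|\lea\rho^{1/2}U^*.
\]
Next apply $A$ to \eqref{YR} and use \eqref{expand} again. In the terms where a coefficient is differentiated, Lemma~\ref{l:weight}(a) lets us replace it by its linear part. It follows that
\[
D_tAY+|1-Y|^2\partial_\alpha AR\qquad\text{and}\qquad\lambda^{1/2}\big(D_tAR-i(1+a)AY\big)
\]
are of order $0$. The equations also give
\begin{equation}\label{Dt}
|D_t\partial_\alpha^jY+\partial_\alpha^{j+1}R|+|D_t\partial_\alpha^jR-i\partial_\alpha^jY|\lea\rho,\qquad j<m_0 .
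\end{equation}
On the range of $A$ we have $\partial_\alpha=-i\Omega^2$. So the principal terms in $\PP_\pm U_\pm^A$ cancel. By \eqref{expand2}, \eqref{Dt} and the bound for $D_ta$,
\begin{equation}\label{diag}
\PP_\pm U_\pm^A\ \text{ is of order $0$, for every $A$.}
\end{equation}

\medskip
{\bf C. Removal of the quadratic terms.} Take the sign $+$; the other sign is identical. There are two kinds of terms in \eqref{diag}.

Consider first a term $fU_+^{A'}$. Since $f$ carries at least one derivative, \eqref{Dt} provides $\tilde f$ with $|D_t\tilde f-f|\lea\rho$. Namely, $\tilde f=-\partial_\alpha^{j-1}Y$ if $f=\partial_\alpha^jR$, and $\tilde f=-i\partial_\alpha^jR$ if $f=\partial_\alpha^jY$, and similarly for the conjugates. Then
\[
\PP_+(\tilde fU_+^{A'})=(D_t\tilde f)U_+^{A'}+\tilde f\,\PP_+U_+^{A'}-i\cc^{1/2}[\Omega,\tilde f]\cc^{1/2}U_+^{A'}.
\]
The middle term is an error by \eqref{diag}, and the last is of order $1$ by \eqref{expand2}. So the right side is $fU_+^{A'}$ plus an expression of order $1$.

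Consider next a term $fU_-^{A'}$, and let $A''=(\lambda/|D|)^{1/2}A'$. The computation just made shows that $\PP_-(fU_-^{A''})$ is of order $0$. Since $\PP_+=\PP_--2i\cc^{1/2}\Omega\,\cc^{1/2}$,
\[
\PP_+\big(\tfrac i2\lambda^{-1/2}fU_-^{A''}\big)=fU_-^{A'}+(\text{order }1).
\]

Subtracting corrections of these two kinds from $U_+^A$ raises the order in \eqref{diag} by one. We repeat this, with the appropriate powers of $\lambda^{-1/2}$. After $2K$ steps only errors remain. Each correction is $\lea\rho^{1/2}U^*$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:high}}
With $\theta=\la(X-x_0)/T\ra^{-2}$, define
\[
E(v)^2=\sup_{x_0}\Big(\sup_{0\le t\le T'}\int\theta|v|^2\,d\alpha+\delta^{-1}\int_0^{T'}\!\!\int\theta\rho|v|^2\,d\alpha\,dt\Big),\qquad E_\lambda=E(U_\lambda).
\]
Replacing $\theta$ by $\chi((X-x_0)/T)$ gives an equivalent norm. A translation by $y$ changes $\theta$ and $\theta\rho$ by at most a factor $C\la y\ra^4$. Hence convolution with $k_\lambda$ is bounded for $E$, and
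\[
E(U^*)\lesssim E_\lambda^*:=\sum_{\lambda'\ge\lambda/C_1}(\lambda'/\lambda)^3E_{\lambda'} .
\]

Given $x_0$, take $q$ from Lemma~\ref{l:weight} and set
\[
\mu=\chi\big((X-x_0)/T\big)\,\big(1-\delta^{-1}q(t,X)\big).
\]
The second factor lies in $[\frac12,2]$. Since $D_tX=\Re R$ and $|R|\lesssim\delta_1$, Lemma~\ref{l:weight}(b) gives
\[
D_t\mu\le-\tfrac12\delta^{-1}\chi\rho+C\theta\big(\delta^{-1}e(t)+T^{-1}\delta_1\big),\qquad|\mu_\alpha|\lesssim\theta\big(T^{-1}+\delta^{-1}\Lambda^{1/10}\rho\big).
\]
For $V$ as in Lemma~\ref{l:reduce} we compute
\[
\frac d{dt}\int\mu|V|^2\,d\alpha=\int D_t\mu\,|V|^2\,d\alpha\pm i\big\la[\mu,\Omega]\cc^{1/2}V,\cc^{1/2}V\big\ra+2\Re\int\mu\bar V\,\PP_\pm V\,d\alpha .
\]
The kernel of $\Omega$ has mass $O(\lambda^{1/2})$ and decays rapidly on the scale $1/\lambda$. So the commutator term is
\[
\lesssim\lambda^{-1/2}\int\theta\big(T^{-1}+\delta^{-1}\Lambda^{1/10}\rho\big)(U^*)^2\,d\alpha .
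\]
As $\lambda\ge\Lambda^{1/2}$, its time integral is $O(\Lambda^{-1/10}E(U^*)^2)$. The last term, and the positive part of the bound for $D_t\mu$, contribute $\lea\delta E(U^*)^2$. By \eqref{YRsize}, the initial value of $\int\mu|V|^2$ is $O(T\lambda^{10-2n})$. Therefore
\[
E(V)\lesssim T^{1/2}\lambda^{5-n}+\Lambda^{-1/20}E_\lambda^* .
\]

We recover $Y_\lambda$ and $\lambda^{1/2}R_\lambda$ from the $U_\pm^A$, using both signs and two choices of $A$. By the first bound in Lemma~\ref{l:reduce},
\begin{equation}\label{rec}
E_\lambda\lesssim T^{1/2}\lambda^{5-n}+\Lambda^{-1/20}E_\lambda^*,\qquad\lambda\ge\Lambda^{1/2}.
\end{equation}
For $1\le\lambda<\Lambda^{1/2}$ we have $E_\lambda\lesssim T$, by \eqref{YRsize} and \eqref{rho}. The quantity
\[
\mathcal E=\sup_{\lambda\ge1}(\lambda/\Lambda^{1/2})^{n-5}E_\lambda
\]
is finite because the solution is smooth. By \eqref{rec} it satisfies $\mathcal E\lesssim T+\Lambda^{-1/20}\mathcal E$. So $\mathcal E\lesssim T$ for small $\epsilon$.

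Bernstein's inequality gives $\|U_\lambda\|_{L^\infty}\lesssim\lambda^{1/2}E_\lambda$. Summing over $\lambda$, we get $\|(Y,R)\|_{C^{n-6}}\lesssim T\Lambda^{n/2}$. Lemma~\ref{l:coord}(b) completes the proof.\qed

\section{Lifespan bounds}\label{s:proof}

\subsection{Proof of Theorem~\ref{t:main}}
By time reversal we may take $t\ge0$. Suppose first that the data are in $H^\infty(\R)$, or smooth and periodic. By \cite{wu97} and \cite[Theorem 1]{HIT} there is a unique smooth local solution. It can be continued as long as the control norms of \cite{HIT} stay bounded, and in particular as long as $(Y,R)$ stays small in $C^2$.

Fix $T\in[1,\epsilon^{-2+\kappa}]$. By \eqref{data} and Lemma~\ref{l:coord}, the assumptions \eqref{boot1} and \eqref{boot2} hold for small $T'$. Their left sides depend continuously on $T'$. Since $\delta^{1/10}\le\Lambda^{-C_0/20}$ and $T\le\epsilon^{-2}$, Propositions~\ref{p:low} and \ref{p:high} improve them by a factor $\frac12$, provided that $C_0$ is large and $\epsilon$ is small. Hence the solution exists on $[0,T]$ and satisfies \eqref{low1} and \eqref{low2} there. Choosing $T=\la t\ra$ gives \eqref{main1} and \eqref{main2}.

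For general data we may assume that $\psi_0(0)=0$. We mollify on the scale $1/L$ and multiply by $\chi(x/L)$. This gives $C_0^\infty$ data of size $O(\epsilon)$ in $\CC^n$, uniformly in $L\ge1$. The corresponding solutions obey the bounds above uniformly in $L$, and the equations control their time derivatives. So a subsequence converges locally uniformly, with $l+1$ space derivatives. The complex velocities are bounded and holomorphic in the fluid, and so are their first two derivatives. They also converge along a subsequence, up to the boundary.

It remains to check the condition at infinite depth. As $\psi_t$ and $\psi_x$ are bounded, $\psi(t)$ is H\"older continuous of order $\frac12$, uniformly in $L$. The Poisson formula in conformal coordinates then shows that the velocity is $O(|y|^{-1/2})$, uniformly in $L$. Thus the limit solves \eqref{ww}. The linear solutions converge locally as well, since the low frequency kernels involved decay like $x^{-2}$. So \eqref{main1} and \eqref{main2} pass to the limit.\qed

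\subsection{Proof of Theorem~\ref{t:sharp}}
We use the following part of the global result of Alazard and Delort \cite{AD,AD2}. Given $N$, a sufficiently small multiple of any $C_0^\infty$ datum at $t=1$ generates a global $H^\infty$ solution with
\[
\|(\eta,|D|^{1/2}\psi)(t)\|_{L^\infty}\lesssim t^{-1/2},\qquad\|(\eta,|D|^{1/2}\psi)(t)\|_{H^N}\lesssim t,\qquad t\ge1 .
\]
Fix such a solution with $\eta(1)\ne0$. If $N$ is large in terms of $n$ and $\kappa$, interpolation gives
\[
\|(\eta,\psi)(\tau)\|_{\CC^n}\lesssim\epsilon^{1+\kappa/4}\qquad\text{for }\tau=\epsilon^{-2-\kappa}.
\]
Let $\lambda=\epsilon^{-\kappa/(8n)}$. By scaling and time reversal,
\[
\big(\lambda^{-1}\eta,\,-\lambda^{-3/2}\psi\big)(\tau-\lambda^{1/2}t,\lambda x)
\]
is a solution. Its data have norm $\lesssim\lambda^n\epsilon^{1+\kappa/4}\ll\epsilon$ in $\CC^n$. At time $\lambda^{-1/2}(\tau-1)\le\tau$ its surface is $\lambda^{-1}\eta(1,\lambda x)$. The maximal slope of this surface does not depend on $\epsilon$, and its second derivative has size $\lambda$.\qed

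\appendix
\section{Eulerian and holomorphic variables}\label{s:app}

\begin{lemma}\label{l:coord}
Let $(\eta,\psi)$ be in $H^\infty(\R)$, or smooth and periodic, and let $j\ge1$. The constants below depend only on $j$.

a) If $\|\eta\|_{C^{j+2}}$ is small enough, then
\[
\|(\W,Y)\|_{C^j}\lesssim\|\eta\|_{C^{j+2}},\qquad\|R\|_{C^j}\lesssim\min\big\{\|g\|_{C^j},\ \|(\eta,\psi)\|_{\CC^{j+2}}\big\}.
\]

b) If $\|(Y,R)\|_{C^1}$ is small enough, then $\|(\eta_x,g)\|_{C^j}\lesssim\|(Y,R)\|_{C^j}$.
\end{lemma}

\begin{proof}
a) By a dyadic decomposition,
\[
\|\partial_\alpha Pf\|_{C^{j+1/2}}\lesssim\|f'\|_{C^{j+1/2}}+\sup_{\alpha\ne\beta}\frac{|f(\alpha)-f(\beta)|}{|\alpha-\beta|^{1/2}} .
\]
Since $\Im W=\eta\circ X$ and $X_\alpha=1+\Re\W$, we have $\W=2i\partial_\alpha P(\eta\circ X)$ and
\[
\|\W\|_{C^{j+1/2}}\lesssim\|\eta\|_{C^{j+2}}\big(1+\|\W\|_{C^{j+1/2}}\big)^{j+2}.
\]
The conformal map depends continuously on the smooth domain. A continuity argument along the surfaces $\sigma\eta$, $0\le\sigma\le1$, therefore gives the bound for $\W$, and hence for $Y$. The two bounds for $R$ follow from
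\[
R=\frac g{z_x}\circ X=2(1-Y)\,\partial_\alpha P(\psi\circ X).
\]

b) The functions $\eta_x\circ X=\Im\W/(1+\Re\W)$ and $g\circ X=R\,(1+i\eta_x\circ X)$ are smooth functions of $(Y,R)$ which vanish at the origin. Also $\partial_x=(1+\Re\W)^{-1}\partial_\alpha$. The claim follows from the chain rule and the interpolation inequalities in $C^j$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} M.~J. Ablowitz, A.~S. Fokas and Z.~H. Musslimani, On a new non-local formulation of water waves, \emph{J. Fluid Mech.} 562 (2006).

\bibitem{AIT} A. Ai, M. Ifrim and D. Tataru, Two dimensional gravity waves at low regularity I: Energy estimates, arXiv:1910.05323.

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily, Cauchy theory for the gravity water waves system with non localized initial data, arXiv:1305.0457.

\bibitem{AD} T. Alazard and J.-M. Delort, Global solutions and asymptotic behavior for two dimensional gravity water waves, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

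\bibitem{AD2} T. Alazard and J.-M. Delort, Sobolev estimates for two dimensional gravity water waves, \emph{Ast\'erisque} 374 (2015).

\bibitem{AlIT} T. Alazard, M. Ifrim and D. Tataru, A Morawetz inequality for water waves, \emph{Amer. J. Math.} 144 (2022).

\bibitem{Alinhac} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, \emph{Invent. Math.} 145 (2001).

\bibitem{BFP} M. Berti, R. Feola and F. Pusateri, Birkhoff normal form and long time existence for periodic gravity water waves, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{Bourgain} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I, \emph{Geom. Funct. Anal.} 3 (1993).

\bibitem{Cordoba} A. C\'ordoba, The Kakeya maximal function and the spherical summation multipliers, \emph{Amer. J. Math.} 99 (1977).

\bibitem{CS} W. Craig and C. Sulem, Numerical simulation of gravity waves, \emph{J. Comput. Phys.} 108 (1993).

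\bibitem{CW} W. Craig and P. Worfolk, An integrable normal form for water waves in infinite depth, \emph{Phys. D} 84 (1995).

\bibitem{DIP1} Y. Deng, A.~D. Ionescu and F. Pusateri, On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates, arXiv:2211.10826.

\bibitem{DIP2} Y. Deng, A.~D. Ionescu and F. Pusateri, On the wave turbulence theory of 2D gravity waves, II: propagation of randomness, arXiv:2504.14304.

\bibitem{DZ} A.~I. Dyachenko and V.~E. Zakharov, Is free-surface hydrodynamics an integrable system?, \emph{Phys. Lett. A} 190 (1994).

\bibitem{Grunrock} A. Gr\"unrock, Bi- and trilinear Schr\"odinger estimates in one space dimension with applications to cubic NLS and DNLS, \emph{Int. Math. Res. Not.} (2005).

\bibitem{Guo} S. Guo, On the 1D cubic nonlinear Schr\"odinger equation in an almost critical space, arXiv:1411.0503.

\bibitem{HIT} J.~K. Hunter, M. Ifrim and D. Tataru, Two dimensional water waves in holomorphic coordinates, \emph{Comm. Math. Phys.} 346 (2016); arXiv:1401.1252.

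\bibitem{IT2} M. Ifrim and D. Tataru, Two dimensional water waves in holomorphic coordinates II: global solutions, \emph{Bull. Soc. Math. France} 144 (2016).

\bibitem{IT-cubic} M. Ifrim and D. Tataru, Global solutions for 1D cubic defocusing dispersive equations: Part I, \emph{Forum Math. Pi} 11 (2023).

\bibitem{IWZ} M. Ifrim, J. Wilkening and X. Zhao, Local well-posedness of spatially quasiperiodic gravity water waves in two dimensions, arXiv:2603.23908.

\bibitem{IP} A.~D. Ionescu and F. Pusateri, Global solutions for the gravity water waves system in 2d, \emph{Invent. Math.} 199 (2015).

\bibitem{Klaus} F. Klaus, Global well-posedness of defocusing cubic NLS in $M^{\infty,1}(\R)$, arXiv:2609.29147.

\bibitem{Rich} S. Richardson, Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel, \emph{J. Fluid Mech.} 56 (1972).

\bibitem{Schippa} R. Schippa, On smoothing estimates in modulation spaces and the nonlinear Schr\"odinger equation with slowly decaying initial data, arXiv:2105.02155.

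\bibitem{Simson} P. Simson, Hamiltonian symmetry behind the vanishing of four-wave interactions at non-trivial resonances for one-dimensional deep-water waves, arXiv:2611.27279.

\bibitem{Su} Q. Su, Partial justification of the Peregrine soliton from the 2D full water waves, \emph{Arch. Ration. Mech. Anal.} 237 (2020).

\bibitem{TVV} T. Tao, A. Vargas and L. Vega, A bilinear approach to the restriction and Kakeya conjectures, \emph{J. Amer. Math. Soc.} 11 (1998).

\bibitem{wu97} S. Wu, Well-posedness in Sobolev spaces of the full water wave problem in 2-D, \emph{Invent. Math.} 130 (1997).

\bibitem{wu09} S. Wu, Almost global wellposedness of the 2-D full water wave problem, \emph{Invent. Math.} 177 (2009).

\bibitem{wu20} S. Wu, The quartic integrability and long time existence of steep water waves in 2D, arXiv:2010.09117.

\bibitem{Zak} V.~E. Zakharov, Stability of periodic waves of finite amplitude on the surface of a deep fluid, \emph{J. Appl. Mech. Tech. Phys.} 9 (1968).

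\bibitem{Zheng} F. Zheng, Long-term regularity of 2D gravity water waves, arXiv:2206.10350.

\end{thebibliography}

\end{document}
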